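# Global large solutions of the one-dimensional Navier–Stokes–Fourier equations for a hard-sphere gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness and exponential relaxation for the one-dimensional Navier–Stokes–Fourier equations of an ideal gas whose viscosity and heat conductivity are proportional to $\sqrt\theta$. This is the law that kinetic theory gives for hard spheres. The data are arbitrary $H^1$ functions with positive density and temperature, and no parameter is assumed small. The theorem also covers the powers $\theta^\alpha$ with $0\le\alpha\le\frac12$, and laws such as $(1+\theta)^\alpha$ for every $\alpha\ge0$. For pure powers with $\alpha>\frac12$, we show that a solution can break down only if $\int\rho\,\theta^{1-2\alpha}dx$ becomes unbounded.

## 1. Introduction

Write $\dot g=g_t+ug_x$. A viscous, heat-conducting ideal gas in one dimension satisfies

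$$
\rho_t+(\rho u)_x=0,\qquad \rho\dot u=\sigma_x,\qquad \rho\dot\theta=q_x+\sigma u_x, \tag{1.1}
$$

where

$$
\sigma=\mu(\theta)u_x-R\rho\theta,\qquad q=\kappa(\theta)\theta_x .
$$

The specific heat is normalized to $1$, and $R>0$ is arbitrary. We work on a circle, or on a bounded interval with $u=\theta_x=0$ at the endpoints.

The Chapman–Enskog expansion of the Boltzmann equation gives coefficients that depend on temperature. For inverse-power forces, both are proportional to $\theta^\alpha$, and hard spheres correspond to $\alpha=\frac12$ [CC]. Global existence for large data with temperature-dependent viscosity is a long-standing problem; see [JK, WZ, WaZ].

### Previous results

For **constant viscosity** the theory is well developed. Kazhikhov and Shelukhin [KS] proved global existence for large data and constant $\kappa$, and Li [Li] extended this to nonnegative density. Temperature-dependent $\kappa$ was treated by Jenssen–Karper [JK], Pan–Zhang [PZ] and Huang–Shi [HS].

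For **temperature-dependent viscosity**, all large-data theorems known to me require a parameter to be small or large in terms of the data.

- Liu, Yang, Zhao and Zou [LYZZ] require the adiabatic exponent to be close to $1$.
- Wang and Zhao [WZ] treat $\mu,\kappa\propto h(1/\rho)\theta^\alpha$, with suitable nonconstant $h$ and small $|\alpha|$.
- Sun–Zhang–Zhao [SZZ], Dong–Guo [DG] and Wang–Zhang [WaZ] treat $\mu\propto\theta^\alpha$ and $\kappa\propto\theta^\beta$, with $\alpha$ below a threshold depending on the data.
- Li, Lu and Shang [LLS] allow vacuum. They assume $\alpha>2$, $\beta>2\alpha+4$, and a boundary temperature that is large in terms of the data.

None of these covers all data for a fixed nonconstant law $\mu(\theta)$.

### New results

We assume that $\mu,\kappa$ are smooth and positive on $(0,\infty)$, and that for some constant $\Lambda$,

$$
\Lambda^{-1}\mu\le\kappa\le\Lambda\mu,\qquad 0\le\theta\mu'\le\Lambda\mu,\qquad \theta^2|\mu''|\le\Lambda\mu. \tag{H}
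$$

Initial data are *admissible* if $\rho_0,u_0,\theta_0\in H^1$, $\min\rho_0>0$ and $\min\theta_0>0$. On an interval we also require $u_0=0$ at the endpoints. A *strong solution* has $\rho,\theta>0$ and, on compact time intervals,

$$
(\rho,u,\theta)\in C_tH^1_x,\qquad (u,\theta)\in L^2_tH^2_x\cap H^1_tL^2_x .
$$

**Theorem A.** *Assume (H) and*

$$
\liminf_{\theta\to0}\ \mu(\theta)/\sqrt\theta>0. \tag{1.2}
$$

*For all admissible data, (1.1) has a unique global strong solution. There are $c,C>0$, depending on the data and the coefficients, such that for all $t\geq 0$*

$$
c\le\rho,\theta\le C,\qquad \|(\rho,u,\theta)(t)\|_{H^1}\le C,\qquad \|(\rho,u,\theta)(t)-(\rho_*,u_*,\theta_*)\|_\infty\le Ce^{-ct}.
$$

*Here $(\rho_*,u_*,\theta_*)$ is the constant state determined by the conserved quantities, with $u_*=0$ on an interval.*

For every adiabatic exponent, and any smooth $\kappa$ comparable to $\mu$, this covers:

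- the hard-sphere law $\mu=\tilde\mu\sqrt\theta$, with any $\tilde\mu>0$;
- $\mu=\tilde\mu\theta^\alpha$ for all $0\le\alpha\le\frac12$;
- $\mu=\tilde\mu(1+\theta)^\alpha$ and $\mu=\tilde\mu(\sqrt\theta+\theta^\alpha)$ for all $\alpha\ge0$;
- every Chapman–Enskog power law, and Sutherland's law $\theta^{3/2}/(\theta+S)$, once modified below an arbitrarily small temperature chosen independently of the data.

Theorem A follows from a criterion that needs only (H), and so applies to the unmodified laws as well.

**Theorem B.** *Assume (H), and let $[0,T)$ be the maximal interval of existence of the strong solution with admissible data. If*

$$
\sup_{t<T}\int\frac{\rho\,\theta}{\mu(\theta)^2}\,dx<\infty, \tag{1.3}
$$

*then $T=\infty$ and all conclusions of Theorem A hold. In particular, breakdown in finite time is impossible while the temperature stays away from zero.*

Under (H) and (1.2) we have $\theta/\mu^2\le C(1+\theta)$, so (1.3) follows from conservation of mass and energy. For hard spheres, the integral in (1.3) is a multiple of the total mass. It therefore suffices to prove Theorem B.

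We do not prove (1.3) for pure powers with $\alpha>\frac12$. We also do not treat vacuum, unbounded domains, or unequal exponents in $\mu$ and $\kappa$.

### Method

The specific volume $v=1/\rho$ satisfies

$$
\dot v=\frac{\sigma}{\mu}\,v+\frac{R\theta}{\mu}. \tag{1.4}
$$

The arguments of [KS, Li] use momentum conservation to control $\int\sigma\,dt$ along a particle path. We need to control $\int\sigma/\mu(\theta)\,dt$, and no conservation law does this. There are two main steps.

In Section 3 we bound all moments of $u$, $\theta$ and $1/\theta$ without any pointwise bound on the density. The pressure terms are cancelled by a two-point functional localized in the $(u,\theta)$ half-plane. It is inspired by Bony's functional in kinetic theory [Bo, BCP].

In Section 4 we expand $1/\mu(\theta)$ at a particle in terms of coarse-grained temperatures on dyadic scales. At each scale, $-\sigma$ is the time derivative of a relative momentum, up to a spatial average. We integrate by parts in time at each scale and sum the errors by Hardy's inequality.

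Sections 5 and 6 complete the proof using parabolic regularity theory.

## 2. Preliminaries

### Reductions and local existence

Reflecting $\rho,\theta$ evenly and $u$ oddly reduces the interval problem to the periodic one, since uniqueness preserves this symmetry. After a change of units and a Galilean transformation, the domain is $\mathbb T=\mathbb R/\mathbb Z$ and

$$
\int\rho\,dx=1,\qquad\int\rho u\,dx=0,\qquad\int\rho\left(\theta+\tfrac12u^2\right)dx=\theta_*. \tag{2.1}
$$

In the mass coordinate $\xi\in\mathbb T$, the system reads

$$
v_t=u_\xi,\quad u_t=\sigma_\xi,\quad\theta_t=q_\xi+\sigma u_\xi,\qquad
\sigma=\frac{\mu u_\xi-R\theta}{v},\quad q=\frac{\kappa\theta_\xi}{v}. \tag{2.2}
$$

This change of variables preserves the class of strong solutions.

There is a unique local strong solution, with lifespan bounded below in terms of the $H^1$ norms and the positive lower bounds of $v_0,\theta_0$. We recall the standard argument. Take $(u,\theta)$ with the given initial values in a ball of $C_tH^1\cap L^2_tH^2\cap H^1_tL^2$ over $[0,\tau]$, and put $v=v_0+\int_0^tu_\xi$. Interpolation gives

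$$
\|v-v_0\|_{L^\infty H^1}+\|\theta-\theta_0\|_{L^\infty L^\infty}+\|(u_\xi,\theta_\xi)\|_{L^2L^\infty}\le C\tau^{1/4},
$$

and likewise for differences. Freeze $\mu/v$ and $\kappa/v$ at $t=0$. The remaining terms then have size and Lipschitz constant $O(\tau^{1/4})$ in $L^2L^2$, so maximal $L^2$ regularity yields a contraction.

From now on we fix a maximal solution satisfying (1.3). Constants, including those implicit in $\lesssim$ and $\asymp$, may depend on this solution but not on $t<T$. The letter $K$ denotes a large exponent that may be increased finitely many times. Sections 2–4 use the Eulerian variable $x$.

### Entropy

Put

$$
W=1+u^2+\theta+\frac1\theta,\qquad
e^2=\frac{\mu u_x^2}{\theta}+\frac{\kappa\theta_x^2}{\theta^2},\qquad
d^2=\frac1\mu\left(\frac{\sigma^2}{\theta}+\frac{q^2}{\theta^2}\right),
$$

with $e,d\ge0$, and let $D(t)=\int e^2dx$. The entropy identity is

$$
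\frac d{dt}\int\rho(\log\theta-R\log\rho)\,dx=D.
$$

Together with (2.1) and $\int\rho\log\rho\ge0$, it gives

$$
\sup_{t<T}\int\rho\log W\,dx+\int_0^TD\,dt\lesssim1. \tag{2.3}
$$

By (H), the functions $\mu^{\pm1}$, $\kappa^{\pm1}$ and $|(1/\mu)'|$ are $\lesssim(\theta+1/\theta)^K$. Also $\mu(2\theta)\asymp\mu(\theta)$.

### Chain rule

For a smooth function $F$ of $Z=(u,\theta)$, the equations give

$$
\rho\dot F=\partial_xJ_F-S_F, \tag{2.4}
$$

where

$$
J_F=F_u\sigma+F_\theta q,\qquad
S_F=(F_{uu}-F_\theta)\sigma u_x+F_{u\theta}(\sigma\theta_x+qu_x)+F_{\theta\theta}\,q\theta_x .
$$

Define the pointwise quantity

$$
[F]=|F|+\theta^{1/2}|F_u|+\theta|F_\theta|+\theta|F_{uu}|+\theta^{3/2}|F_{u\theta}|+\theta^2|F_{\theta\theta}|.
$$

Then $[F_1F_2]\lesssim[F_1][F_2]$, and

$$
|J_F|\lesssim[F]\sqrt\mu\,d,\qquad |S_F|\lesssim[F]\,d\,e. \tag{2.5}
$$

## 3. Moments of all orders

Set

$$
\Gamma_n=W^n(|\sigma|+|q|)+\rho\sqrt{\theta/\mu}+e.
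$$

**Proposition 3.1.** *For every $n\ge1$ and $0\le s\le t<T$,*

$$
\int\rho W^n(x,t)\,dx\le C_n,\qquad\int_s^t\|\Gamma_n\|_2^2\,d\tau\le C_n(1+t-s).
$$

**Proof.** Fix an integer $p\ge4$. Constants in this proof may depend on $p$. Put

$$
Y=\int\rho W^p dx,\qquad E=\theta+u^2,\qquad w=\left(\theta^{-p}+\theta^2E^{p-2}\right)^{1/2}.
$$

Considering the cases $\theta E\le1$ and $\theta E>1$ shows that

$$
W^{p-4}\lesssim w^2\lesssim W^p. \tag{3.1}
$$

*Step 1: a one-point functional.* For a large constant $L\ge p$, let

$$
F=\theta^{-p}+\sum_{j=0}^pL^{j^2}u^{2j}\theta^{p-j}.
$$

Coefficients of this form are used for reaction–diffusion systems, for example in [Ko]. Write $A=F_{uu}-F_\theta$. Direct differentiation gives

$$
A\ge\theta^{-p-1}+\sum_{j=0}^{p-1}L^{(j+1)^2}u^{2j}\theta^{p-1-j},\qquad
F_{\theta\theta}\ge\theta^{-p-2}+\sum_{j=0}^{p-2}L^{j^2}u^{2j}\theta^{p-2-j},
$$

$$
F_{u\theta}=\sum_{j=1}^{p-1}2j(p-j)L^{j^2}u^{2j-1}\theta^{p-1-j}.
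$$

Compare term $j$ of the last sum with the geometric mean of term $j$ of the first sum and term $j-1$ of the second. Since $(j+1)^2+(j-1)^2=2j^2+2$,

$$
|F_{u\theta}|\le p^3L^{-1}\sqrt{AF_{\theta\theta}}. \tag{3.2}
$$

Substituting $u_x=(\sigma+R\rho\theta)/\mu$ and $\theta_x=q/\kappa$ into $S_F$, we get

$$
S_F=Q+\rho(a\sigma+bq),\qquad a=\frac{R\theta}{\mu}A,\quad b=\frac{R\theta}{\mu}F_{u\theta},
$$

where

$$
Q=\frac A\mu\sigma^2+F_{u\theta}\Big(\frac1\mu+\frac1\kappa\Big)\sigma q+\frac{F_{\theta\theta}}\kappa q^2 .
$$

By (3.2) and (H), we can fix $L$ so large that

$$
Q\gtrsim(A\sigma^2+F_{\theta\theta}q^2)/\mu\gtrsim w^2d^2.
$$

Thus $F\asymp W^p$, and

$$
\frac d{dt}\int\rho F\,dx+c\|wd\|_2^2\le-\int\rho(a\sigma+bq)\,dx. \tag{3.3}
$$

We have $[u]\lesssim E^{1/2}$, $[\theta^s]\lesssim\theta^s$ and $[1/\mu]\lesssim1/\mu$. Hence $[A]\lesssim\theta^{-p-1}+E^{p-1}$ and $[F_{u\theta}]\lesssim E^{p-3/2}$. It follows that

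$$
\sqrt\theta\,[a]+\theta[b]\lesssim\frac{\sqrt\theta}{\mu}\left(\theta^{-p}+\theta E^{p-1}\right)\lesssim\Phi,
\qquad \Phi:=\frac{\sqrt\theta}{\mu}\,W^{p/2}w. \tag{3.4}
$$

*Step 2: a two-point functional.* We now cancel the right side of (3.3). Fix $\chi\in C_c^\infty((-\frac12,\frac12)^2)$ with $\chi(0)=1$. For two states $Z=(u,\theta)$ and $Z'=(u',\theta')$, define

$$
G(Z,Z')=\chi\Big(\frac{u'-u}{\sqrt\theta},\frac{\theta'-\theta}{\theta}\Big)\big(a(Z)(u'-u)+b(Z)(\theta'-\theta)\big).
$$

Write $Z\sim Z'$ if $\frac12\le\theta'/\theta\le2$ and $|u-u'|^2\le\theta+\theta'$. This relation is symmetric and holds on the support of $G$. Each of $\theta,\mu,E,W,\Phi$ takes comparable values at related states.

On the support of $G$, both arguments of $\chi$ have $[\,\cdot\,]\lesssim1$ with respect to either state. So (3.4) gives

$$
[G(\cdot,Z')](Z)+[G(Z,\cdot)](Z')\lesssim\Phi(Z)\mathbf 1_{Z\sim Z'}. \tag{3.5}
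$$

On the diagonal $Z=Z'$ we have

$$
\nabla_{Z'}G=-\nabla_ZG=(a,b). \tag{3.6}
$$

Let $k$ be the $1$-periodic function equal to $\frac12-z$ for $0<z<1$, so that $k'=\delta_0-1$ on $\mathbb T$. Define

$$
B(t)=\iint k(x-x')\,G(Z(x),Z(x'))\,\rho(x)\rho(x')\,dx\,dx'.
$$

Differentiate $B$ along pairs of particles. Particles do not cross, so the derivative of $k(x-x')$ is $-(u(x)-u(x'))$. For the derivative of $G$, apply (2.4) in each variable and integrate the flux by parts. By (3.6), the Dirac mass in $k'$ contributes $\int\rho(a\sigma+bq)\,dx$ for each variable.

The remaining terms are bounded by (2.5) and (3.5). With

$$
m(x,t)=\int\rho(x')\,\mathbf 1_{Z(x')\sim Z(x)}\,dx',
$$

we obtain

$$
\Big|B'-2\int\rho(a\sigma+bq)\,dx\Big|\lesssim\int m\,\Phi\,\big(\rho\sqrt\theta+\sqrt\mu\,d+d\,e\big)\,dx,
\qquad |B|\lesssim\int\rho\,m\,\Phi\,dx. \tag{3.7}
$$

*Step 3: the errors.* Related states have comparable weights. Therefore (2.1), (1.3), (2.3) and the definition of $Y$ give the pointwise bounds

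$$
m\theta\lesssim1,\qquad\frac{m\theta}{\mu^2}\lesssim1,\qquad m\log W\lesssim1,\qquad mW^p\lesssim Y.
$$

This is the only use of (1.3). The first two bounds imply $m\theta/\mu\lesssim1$. Hence

$$
m\Phi\sqrt\theta\lesssim W^p,
$$

$$
m\Phi\sqrt\mu=\Big(\frac{m\theta}\mu\Big)^{1/2}(mW^p)^{1/2}w\lesssim Y^{1/2}w,
$$

$$
m\Phi=\Big(\frac{m\theta}{\mu^2}\Big)^{1/2}(mW^p)^{1/2}w\lesssim\min\Big\{Y^{1/2}w,\ \frac{W^p}{\sqrt{\log W}}\Big\}.
$$

The first right side in (3.7) is thus $\lesssim Y+Y^{1/2}(1+D^{1/2})\|wd\|_2$. Also $|B|\le\varepsilon Y+C_\varepsilon$ for every $\varepsilon>0$.

For a large constant $C_0$, the quantity $N=\int\rho F\,dx+\frac12B+C_0$ therefore satisfies $N\asymp Y$. Combining (3.3) and (3.7) gives

$$
N'+c\|wd\|_2^2\le C(1+D)N. \tag{3.8}
$$

*Step 4: uniformity in time.* If $T<\infty$, Gronwall's lemma and (2.3) bound $Y$ and $\int_0^T\|wd\|_2^2$.

If $T=\infty$, choose $t_i\in[i,i+1]$ with $D(t_i)\to0$. By (2.3), at each time there is a point where $\theta\asymp1$. The strictly increasing function $\int_1^\theta\sqrt{\kappa(s)}\,s^{-1}ds$ has spatial oscillation at most $D^{1/2}$. Hence $\theta(\cdot,t_i)\asymp1$ for large $i$.

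Since $u$ vanishes somewhere by (2.1), we also get $\|u(t_i)\|_\infty\lesssim D(t_i)^{1/2}$. So $Y(t_i)\lesssim1$. Apply (3.8) on each interval $[t_i,t_i+2]$, and once on a bounded initial interval.

In both cases,

$$
Y\lesssim1,\qquad\int_s^t\|wd\|_2^2\,d\tau\lesssim1+t-s.
$$

Finally,

$$
R\rho\sqrt{\theta/\mu}=\sqrt{\mu/\theta}\,u_x-\sigma/\sqrt{\mu\theta}\le e+d.
$$

By (3.1), $\Gamma_n\lesssim wd+e$ when $p$ is large in terms of $n$. ∎

## 4. Bounds for the density

We first record an estimate on arcs, at a fixed time.

**Lemma 4.1.** *For an arc $I\subseteq\mathbb T$, put $W_+=\max_IW$ and $\omega=\operatorname{osc}_Iu+\operatorname{osc}_I\theta$. For every $K$ there is $n$ such that, uniformly in $I$,*

$$
W_+^K\,\omega\int_I\big(|\sigma|+|q|+\rho\omega\big)\,dx\lesssim\Big(\int_I\Gamma_n\Big)^{3/2}\Big(\int_Ie\Big)^{1/2}. \tag{4.1}
$$

*Moreover, for every $K$,*

$$
\int_s^t\|W\|_\infty^K\,d\tau\lesssim1+t-s. \tag{4.2}
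$$

**Proof.** Let $W_-=\min_IW$, $A=\int_I\Gamma_n$ and $\beta=\int_Ie$, so that $\beta\le A$. Clearly $\omega\lesssim W_+$. After enlarging $K$, we also have

$$
\omega\lesssim W_+^K\min(1,\beta),\qquad\rho\lesssim W^K\Gamma_n.
$$

Put $\ell=12K+4$. For $n\ge2K$ large enough, Proposition 3.1 gives

$$
W_+^\ell-W_-^\ell+\omega W_-^\ell\lesssim\int_IW^{\ell+1}(|u_x|+|\theta_x|)\lesssim\int_IW^n(|\sigma|+|q|+\rho)\lesssim1+A. \tag{4.3}
$$

For $I=\mathbb T$ we have $W_-\lesssim1$, and (4.2) follows.

For general $I$, (4.3) bounds both $(W_+/W_-)^\ell$ and $\omega W_-^\ell$ by $C(1+A)$. Consequently

$$
W_+^{3K}\omega\lesssim W_+^{3K+1}\omega^{1/4}=(W_+/W_-)^{\ell/4}(\omega W_-^\ell)^{1/4}\lesssim(1+A)^{1/2}.
$$

The left side of (4.1) is therefore at most

$$
CA\min(1,\beta)\big(W_+^{2K}W_-^{-n}+W_+^{3K}\omega\big)\lesssim A(1+A)^{1/2}\min(1,\beta).
$$

If $A\ge1$, use $\min(1,\beta)\le\beta^{1/2}$. If $A\le1$, use $\beta\le(A\beta)^{1/2}$. ∎

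**Proposition 4.2.** *Along every particle path $X$, and for all $0\le s\le t<T$,*

$$
-C(1+t-s)\le\int_s^t\frac{\sigma}{\mu(\theta)}(X(\tau),\tau)\,d\tau\le C-c(t-s).
$$

*The constants do not depend on the path.*

**Proof.** Write $V=u(X(t),t)$, $\sigma_X=\sigma(X(t),t)$ and $f=1/\mu$. Use the coordinate $z=x-X(t)\in[-\frac12,\frac12]$.

*Step 1: coarse-graining.* Let $\eta_0=1$, and let $\eta_j=(1-2^j|z|)_+$ for $j\ge1$. These weights decrease with $j$. Let $I_j$ be the support of $\eta_j$. Define

$$
M_j=\int\rho\eta_j\,dx,\qquad\langle g\rangle_j=\frac1{M_j}\int\rho\eta_jg\,dx,\qquad U_j=\langle u\rangle_j,
$$

and the coarse-grained temperature

$$
\vartheta_j=\big\langle\theta+\tfrac12(u-U_j)^2\big\rangle_j .
$$

By (2.1), $\vartheta_0=\theta_*$ is constant. By continuity, $\vartheta_j\to\theta(X(t),t)$ locally uniformly in $t$. Jensen's inequality gives

$$
\vartheta_j+\vartheta_j^{-1}\le\langle W\rangle_j. \tag{4.4}
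$$

For $j\ge1$, define $M_j^\pm$ and $U_j^\pm$ in the same way, integrating only over $\{\pm z>0\}$. Set

$$
P_j=\frac{M_j^+M_j^-}{M_j}\,(U_j^+-U_j^-),\qquad\delta_j=f(\vartheta_j)-f(\vartheta_{j-1}).
$$

No mass crosses $z=0$, so (1.1) gives

$$
\begin{aligned}
\dot M_j^\pm&=\int_\pm\rho(u-V)\eta_j'\,dx,\\
M_j^\pm\dot U_j^\pm&=\mp\sigma_X+\int_\pm\big(-\sigma+\rho(u-V)(u-U_j^\pm)\big)\eta_j'\,dx,\\
M_j\dot\vartheta_j&=\int\Big(-q-\sigma(u-U_j)+\rho(u-V)\big(\theta+\tfrac12(u-U_j)^2-\vartheta_j\big)\Big)\eta_j'\,dx.
\end{aligned} \tag{4.5}
$$

The last identity has no heating term because $\vartheta_j$ includes the kinetic energy of relative motion.

In $\dot P_j$, the coefficient of $\sigma_X$ is $-(M_j^-+M_j^+)/M_j=-1$. Write $\dot P_j=-\sigma_X+\mathcal R_j$. Then

$$
\sigma_X\delta_j=-\frac d{dt}(P_j\delta_j)+\mathcal R_j\delta_j+P_j\dot\delta_j. \tag{4.6}
$$

*Step 2: the error terms.* Let $W_+$ and $\omega$ refer to $I_{j-1}$, and put

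$$
\Omega_j=2^j\int_{I_{j-1}}(|\sigma|+|q|+\rho\omega)\,dx.
$$

Both partial derivatives of $(y_1,y_2)\mapsto y_1y_2/(y_1+y_2)$ lie in $[0,1]$ for $y_1,y_2>0$. Using this fact, $\omega\lesssim W_+$ and $\dot\vartheta_0=0$, we get from (4.5)

$$
|\mathcal R_j|+M_j|\dot\vartheta_j|+M_{j-1}|\dot\vartheta_{j-1}|\lesssim W_+^2\,\Omega_j.
$$

Also

$$
|P_j|\le M_j\omega\le M_{j-1}\omega,\qquad|\vartheta_j-\vartheta_{j-1}|\lesssim\omega+\omega^2.
$$

By (4.4), $|f'|$ is bounded by a power of $W_+$ between $\vartheta_j$ and $\vartheta_{j-1}$. Lemma 4.1 now gives

$$
|\mathcal R_j\delta_j|+|P_j\dot\delta_j|\lesssim W_+^K\omega\,\Omega_j\lesssim2^j\Big(\int_{I_{j-1}}\Gamma_n\Big)^{3/2}\Big(\int_{I_{j-1}}e\Big)^{1/2}.
$$

We sum these bounds using the discrete Hardy inequality

$$
\sum_{j\ge0}2^j\Big(\int_{I_j}|g|\Big)^2\lesssim\|g\|_2^2 .
$$

It follows from $2^{j/2}\int_{I_j}|g|\lesssim\sum_{i\ge j}2^{(j-i)/2}\|g\|_{L^2(I_i\setminus I_{i+1})}$ and Young's convolution inequality. With Hölder's inequality it yields

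$$
\sum_{j\ge1}\big(|\mathcal R_j\delta_j|+|P_j\dot\delta_j|\big)\lesssim\|\Gamma_n\|_2^{3/2}D^{1/4}. \tag{4.7}
$$

*Step 3: the boundary terms.* We claim that at every time

$$
\sum_{j\ge1}|P_j\delta_j|\lesssim1. \tag{4.8}
$$

Let $h_j=\langle W\rangle_j$. Hölder's inequality and Proposition 3.1 give $h_j\le C_\varepsilon M_j^{-\varepsilon}$ for every $\varepsilon>0$. Also $|P_j|\le\int\rho\eta_j|u|\le M_jh_j$.

First consider indices with $M_j\le\frac12M_{j-1}$. By (4.4),

$$
|P_j\delta_j|\lesssim M_jh_j(h_j^K+h_{j-1}^K)\lesssim M_j^{1/2}.
$$

Along these indices $M_j$ decreases geometrically, so their total contribution is bounded.

For the other indices, $h_j\le2h_{j-1}$. Let $d\nu_j=\rho(\eta_{j-1}-\eta_j)\,dx$, a nonnegative measure of mass $M_{j-1}-M_j$. For any $g$,

$$
M_j\big(\langle g\rangle_{j-1}-\langle g\rangle_j\big)=\int\big(g-\langle g\rangle_{j-1}\big)\,d\nu_j .
$$

Apply this to $g=u$ and $g=\theta+\frac12u^2$. Since $\vartheta_j=\langle\theta+\frac12u^2\rangle_j-\frac12U_j^2$, we obtain

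$$
M_j|\vartheta_j-\vartheta_{j-1}|\lesssim h_{j-1}^2\int W\,d\nu_j.
$$

Therefore

$$
|P_j\delta_j|\lesssim h_{j-1}^{K+3}\int W\,d\nu_j\lesssim M_{j-1}^{-1/4}\int W\,d\nu_j\le\frac{M_{j-1}-M_j}{M_{j-1}^{1/2}}+\int W^2d\nu_j.
$$

The sum of the last expression over $j$ is at most $\int_0^1y^{-1/2}dy+\int\rho W^2dx$. This proves (4.8).

*Step 4: conclusion.* Sum (4.6) over $1\le j\le J$, integrate in time, and let $J\to\infty$. By (4.7), (4.8), (2.3) and Proposition 3.1,

$$
\int_s^t\sigma_X\big(f(\theta(X,\tau))-f(\theta_*)\big)\,d\tau=O\big((1+t-s)^{3/4}\big). \tag{4.9}
$$

It remains to estimate $\int\sigma_X\,d\tau$. The momentum equation and $\int\rho u=0$ give

$$
\frac d{dt}\int\rho u\,k(x-X)\,dx=-\sigma_X+\int\mu u_x\,dx-\int\rho(R\theta+u^2)\,dx.
$$

The integral being differentiated is bounded, by (2.1). From $(\mu u_x)^2\le e\sqrt{\mu\theta}\,(|\sigma|+R\rho\theta)$ we get

$$
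\int\mu|u_x|\,dx\lesssim D^{1/4}(1+\|\Gamma_n\|_2)^{1/2}.
$$

Together with (4.9), this yields

$$
\int_s^t\frac\sigma\mu(X,\tau)\,d\tau=-\frac1{\mu(\theta_*)}\int_s^t\!\!\int\rho(R\theta+u^2)\,dx\,d\tau+O\big((1+t-s)^{3/4}\big).
$$

By (2.1), $\int\rho(R\theta+u^2)\,dx\asymp1$. The proposition follows. ∎

**Corollary 4.3.** *On $\mathbb T\times[0,T)$ we have $\rho\asymp1$ and $\theta\gtrsim1$.*

**Proof.** Along a particle path, (1.4) gives

$$
v(t)=v(0)\exp\Big(\int_0^t\frac\sigma\mu\Big)+R\int_0^t\exp\Big(\int_s^t\frac\sigma\mu\Big)\frac\theta\mu(s)\,ds.
$$

Proposition 4.2 and (4.2) bound $v$ from above. For $t\le1$, the first term bounds $v$ from below. For $t\ge1$, Cauchy–Schwarz and (4.2) give

$$
v(t)\gtrsim\int_{t-1}^t\frac\theta\mu\,ds\ge\Big(\int_{t-1}^t\frac\mu\theta\,ds\Big)^{-1}\gtrsim1.
$$

In (2.2) we now have

$$
\sigma u_\xi\ge-\frac{R^2\theta^2}{4\mu v}\ge-C\|W\|_\infty^K\,\theta.
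$$

The minimum principle gives

$$
\min\theta(t)\ge\min\theta(s)\,\exp\Big(-C\int_s^t\|W\|_\infty^K\,d\tau\Big).
$$

If $t\le1$, take $s=0$. Otherwise use (4.2) to choose $s\in[t-1,t]$ with $\|W(s)\|_\infty\lesssim1$. ∎

## 5. Upper bounds for velocity and temperature

From now on we use the mass coordinate and (2.2). We know that $v\asymp1$, $\mu\gtrsim1$ and $\|\theta(t)\|_2\lesssim1$.

**Lemma 5.1.** *The velocity is bounded on $\mathbb T\times[0,T)$.*

**Proof.** We follow Nash [Na]. Fix $t_0\in(0,T)$ and put $s=\max(0,t_0-1)$. Solve

$$
\varphi_t+(\mu\varphi_\xi/v)_\xi=0
$$

backward from a smooth $\varphi(t_0)\ge0$ of integral $1$. Positivity and the integral are preserved.

The energy identity and Nash's inequality $\|\varphi-1\|_2^6\lesssim\|\varphi_\xi\|_2^2$ give, for $0<\tau\le t_0-s$,

$$
\|\varphi(t_0-\tau)\|_2^2+\int_s^{t_0-\tau}\|\varphi_\xi\|_2^2\,dt\lesssim\tau^{-1/2}.
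$$

Only the lower bound of $\mu/v$ enters this estimate. Summing over dyadic $\tau$ gives $\int_s^{t_0}\|\varphi_\xi\|_2\,dt\lesssim1$. Now

$$
\int u\varphi\,d\xi\,\Big|_{t_0}=\int u\varphi\,d\xi\,\Big|_s+\int_s^{t_0}\!\!\int\frac{R\theta}v\varphi_\xi\,d\xi\,dt.
$$

The last term is bounded. The first term on the right is bounded by $\|u_0\|_\infty$ if $s=0$, and by $C\|u(s)\|_2$ otherwise. Since $\varphi(t_0)$ was arbitrary, the lemma follows. ∎

Write $Q_s(y_1)=[y_1-s,y_1+s]\times[-s^2,0]$ and $Q_s=Q_s(0)$. We use two classical results for a measurable coefficient $\lambda$ lying between two positive constants. The constants in both results depend only on these bounds.

* **Hölder estimate** [LSU, Chapter III, §10]. There is $\gamma\in(0,1)$ such that every bounded weak solution of $z_\tau=(\lambda z_y-g)_y$ in $Q_1$ satisfies $\operatorname{osc}_{Q_s}z\le Cs^\gamma(\|z\|_\infty+\|g\|_\infty)$ for $s\le1$.
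* **Gaussian bounds** [Ar]. The fundamental solution of $\partial_\tau-\partial_y\lambda\partial_y$ on $\mathbb R$ has integral $1$. It is bounded above and below by kernels of the form $Ct^{-1/2}\exp(-c|y-y'|^2/t)$, where $t$ is the elapsed time.

We cannot apply these globally yet, because $\mu(\theta)$ is not known to be bounded. We apply them near a maximum of $\theta$, in the time scale set by that maximum, as in DiBenedetto's intrinsic scaling [DB].

**Proposition 5.2.** *The temperature is bounded on $\mathbb T\times[0,T)$.*

**Proof.** Suppose not, and fix $t_1\in(0,T)$. Then there are arbitrarily large $\Theta$ and points $(\xi_0,t_0)$ with $t_0>t_1$ such that

$$
\theta(\xi_0,t_0)=\Theta=\max_{\mathbb T\times[0,t_0]}\theta.
$$

All constants below are independent of $\Theta$.

*Step 1: rescaling.* Let $r$ be the largest number in $(0,1/\Theta]$ such that $\theta\ge\Theta/2$ on

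$$
|\xi-\xi_0|\le r,\qquad t_0-r^2/\mu(\Theta)\le t\le t_0.
$$

For large $\Theta$ we have $16r^2/\mu(\Theta)<t_1$. Since $r\Theta^2\lesssim\|\theta(t_0)\|_2^2\lesssim1$, we also have $r<1/\Theta$.

Extend the solution periodically, and put $y=(\xi-\xi_0)/r$ and $\tau=\mu(\Theta)(t-t_0)/r^2$. By maximality of $r$,

$$
\min_{Q_1}\theta=\Theta/2. \tag{5.1}
$$

On $\mathbb R\times[-16,0]$ the equations become

$$
u_\tau=(bu_y-g)_y,\qquad\theta_\tau=(\lambda\theta_y)_y+h,\qquad h=bu_y^2-gu_y,
$$

where now

$$
b=\frac{\mu(\theta)}{\mu(\Theta)v},\qquad\lambda=\frac{\kappa(\theta)}{\mu(\Theta)v},\qquad g=\frac{Rr\theta}{\mu(\Theta)v}.
$$

We have $b\asymp\lambda\lesssim1$ everywhere, and $b\asymp1$ where $\theta\ge\Theta/2$. Since $r\theta\le1$, we also have $g+g^2/b\lesssim1$. Thus

$$
-C\le h\le2bu_y^2+C.
$$

*Step 2: the heating is bounded.* Test the velocity equation with $(u-\text{const})\phi^2$, where $\phi$ is a standard cutoff. For $s\le2$ and any $y_1$, this gives

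$$
\iint_{Q_s(y_1)}bu_y^2\lesssim s\Big(\operatorname*{osc}_{Q_{2s}(y_1)}u\Big)^2+s^3.
$$

By (5.1), the Hölder estimate applies to $u$ in $Q_1$. With Lemma 5.1 we obtain

$$
\iint_{Q_2(y_1)}h_+\lesssim1,\qquad\iint_{Q_s}h_+\lesssim s^{1+2\gamma}\quad(s\le\tfrac12). \tag{5.2}
$$

The function $\hat\theta=\max(\theta,\Theta/2)$ satisfies, weakly,

$$
\hat\theta_\tau\le(\hat\lambda\hat\theta_y)_y+h_+,\qquad\hat\lambda=\frac{\kappa(\hat\theta)}{\mu(\Theta)v}\asymp1.
$$

Let $\mathcal G(y,\tau)$ be the corresponding fundamental solution from $(y,\tau)$ to $(0,0)$. Comparison and Duhamel's formula give, for $-4\le\tau<0$,

$$
\int\mathcal G(y,\tau)\big(\Theta-\hat\theta(y,\tau)\big)\,dy\le\int_{-4}^0\!\int\mathcal G\,h_+\lesssim1. \tag{5.3}
$$

For the last inequality, use $\mathcal G\lesssim1/s$ on $Q_s\setminus Q_{s/2}$ and $\mathcal G\lesssim\exp(-|y|)$ outside $Q_{1/2}$. Then sum (5.2) over dyadic $s$ and integer $y_1$.

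For each $\delta>0$, we have $\mathcal G\ge c_\delta>0$ on $[-2,2]\times[-4,-\delta]$. The integrand on the left of (5.3) is nonnegative. Hence

$$
\big|Q_2\cap\{\theta<\tfrac78\Theta\}\big|\le4\delta+C_\delta/\Theta. \tag{5.4}
$$

So this measure tends to zero as $\Theta\to\infty$.

*Step 3: De Giorgi iteration.* The function $z=1-\theta/\Theta$ takes values in $[0,1]$ and satisfies $z_\tau\le(\lambda z_y)_y+C$. Put

$$
l_i=\tfrac14-2^{-i-3},\qquad s_i=1+2^{-i},\qquad\mathcal A_i=|Q_{s_i}\cap\{z>l_i\}|.
$$

Let $\phi_i$ be a standard cutoff that equals $1$ on $Q_{s_{i+1}}$ and vanishes on the parabolic boundary of $Q_{s_i}$. Testing with $(z-l_i)_+\phi_i^2$ gives

$$
\sup_\tau\int\phi_i^2(z-l_i)_+^2\,dy+\iint\lambda\phi_i^2\,|\partial_y(z-l_i)_+|^2\lesssim4^i\mathcal A_i.
$$

Let $\zeta_i=\phi_i(\min(z,\frac12)-l_i)_+$. Since $\lambda\gtrsim1$ where $z\le\frac12$, the one-dimensional Sobolev inequality gives

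$$
\iint\zeta_i^6\lesssim\sup_\tau\|\zeta_i\|_2^4\iint|\partial_y\zeta_i|^2\lesssim(4^i\mathcal A_i)^3.
$$

On the set defining $\mathcal A_{i+1}$ we have $\zeta_i\ge2^{-i-4}$. Thus

$$
\mathcal A_{i+1}\le C\,2^{12i}\mathcal A_i^3.
$$

By (5.4), $\mathcal A_0$ is arbitrarily small for large $\Theta$, and then $\mathcal A_i\to0$. It follows that $\theta\ge\frac34\Theta$ on $Q_1$, which contradicts (5.1). ∎

## 6. Proof of Theorem B

We now have $v\asymp1$, $\theta\asymp1$ and $|u|\lesssim1$. In particular, $D\asymp\|(u_\xi,\theta_\xi)\|_2^2$.

The Hölder estimate, together with the $H^1$ bound on $[0,t_1]$, shows that $u(\cdot,t)$ is bounded in $C^\gamma(\mathbb T)$ uniformly in $t<T$, for some $\gamma>0$.

### The $H^1$ bound

In this section put $a=v/\mu$, $g(\theta)=R\theta/\mu$, and

$$
H=\int(a\sigma^2+vq^2)\,d\xi.
$$

Then $H\lesssim1+D$. Since $a\sigma=u_\xi-g$ and $vq=\kappa\theta_\xi$,

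$$
(a\sigma)_t=\sigma_{\xi\xi}-g'\theta_t,\qquad(vq)_t=(\kappa\theta_t)_\xi.
$$

Locally in time, these identities hold in $L^2H^{-1}$, while $\sigma,q\in L^2H^1\cap L^4L^4$ and $a_t,v_t\in L^2L^2$. So we may test them with $\sigma$ and $q$:

$$
\tfrac12H'+\int(\sigma_\xi^2+\kappa q_\xi^2)\,d\xi=-\int\Big(\kappa q_\xi\sigma u_\xi+g'\sigma\theta_t+\tfrac12a_t\sigma^2+\tfrac12u_\xi q^2\Big)d\xi.
$$

Use the bounds

$$
|u_\xi|\lesssim1+|\sigma|,\qquad|\theta_t|+|a_t|\lesssim1+|q_\xi|+\sigma^2,\qquad\|\sigma\|_\infty\lesssim H^{1/2}+\|\sigma_\xi\|_2.
$$

Young's inequality then gives

$$
H'+c\|(\sigma_\xi,q_\xi)\|_2^2\le C(1+H)^2+C\int\sigma^4d\xi. \tag{6.1}
$$

Let $u^\delta$ be a spatial mollification of $u$ at scale $\delta$. Then $\|u-u^\delta\|_\infty\lesssim\delta^\gamma$ and $\|u^\delta_\xi\|_\infty\lesssim\delta^{-1}$. Integration by parts gives

$$
\int a\sigma^4=\int\sigma^3(u_\xi-g)=-3\int\sigma^2\sigma_\xi(u-u^\delta)+\int\sigma^3(u_\xi^\delta-g).
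$$

Hence

$$
\int\sigma^4d\xi\le C\delta^{2\gamma}\|\sigma_\xi\|_2^2+C_\delta.
$$

For a small fixed $\delta$, (6.1) becomes

$$
H'+c\|(\sigma_\xi,q_\xi)\|_2^2\le C(1+D)(1+H).
$$

By (2.3), every unit interval in $[0,T)$ contains a time at which $H\lesssim1$. Gronwall's lemma, started at such times or at $t=0$, gives

$$
H\lesssim1,\qquad\int_s^t\|\sigma_\xi\|_2^2\,d\tau\lesssim1+t-s. \tag{6.2}
$$

So $u$ and $\theta$ are bounded in $H^1$.

Next, differentiate $(\log v)_t=\sigma/\mu+g/v$ in $\xi$. The function $\zeta=(\log v)_\xi$ satisfies

$$
\zeta_t+\frac gv\,\zeta=\Big(\frac\sigma\mu\Big)_\xi+\frac{g'\theta_\xi}v.
$$

Here $g/v\gtrsim1$, and the right side has $L^2$ norm $\lesssim1+\|\sigma_\xi\|_2$. By (6.2), $\zeta$ is bounded in $L^2$.

Thus $(v,u,\theta)$ is bounded in $H^1$ on $[0,T)$, with $v$ and $\theta$ bounded away from zero. Local existence forces $T=\infty$.

### Exponential convergence

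Let

$$
\mathcal E=\int\Big(\tfrac12u^2+R\theta_*(v-1-\log v)+\theta-\theta_*-\theta_*\log\frac\theta{\theta_*}\Big)d\xi.
$$

Then $\mathcal E'=-\theta_*D$ and $\mathcal E\asymp\|(v-1,u,\theta-\theta_*)\|_2^2$. By (2.1) and Poincaré's inequality, $\|(u,\theta-\theta_*)\|_2^2\lesssim D$.

Since $\int v\,d\xi=1$, the function $v-1$ has a periodic primitive $\psi$ of mean zero. It satisfies $\psi_t=u$. We have

$$
\sigma+R\theta_*=\frac{\mu u_\xi-R(\theta-\theta_*)+R\theta_*(v-1)}v,
$$

and therefore

$$
\frac d{dt}\int u\psi\,d\xi=\int u^2d\xi-\int(\sigma+R\theta_*)(v-1)\,d\xi\le CD-c\|v-1\|_2^2.
$$

For small $\varepsilon>0$, the functional $\mathcal L=\mathcal E+\varepsilon\int u\psi\,d\xi$ satisfies $\mathcal L\asymp\mathcal E$ and $\mathcal L'\le-c\mathcal L$. This gives exponential decay in $L^2$. Interpolation with the $H^1$ bound gives exponential decay in $L^\infty$.

Since $\rho\asymp1$, all these bounds transfer to the Eulerian variable. Finally, if $\theta$ is bounded away from zero, then $\theta/\mu^2\lesssim\theta$, so (1.3) holds by conservation of energy. This proves Theorem B, and with it Theorem A. ∎

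## References

[Ar] D. G. Aronson, Bounds for the fundamental solution of a parabolic equation, *Bull. Amer. Math. Soc.* 73 (1967), 890–896.

[BCP] A. Biryuk, W. Craig, V. Panferov, Strong solutions of the Boltzmann equation in one spatial dimension, *C. R. Math. Acad. Sci. Paris* 342 (2006), 843–848.

[Bo] J.-M. Bony, Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann, en dimension 1 d'espace, *Journées Équations aux dérivées partielles* (1987).

[CC] S. Chapman, T. G. Cowling, *The Mathematical Theory of Non-uniform Gases*, 3rd ed., Cambridge University Press, 1970.

[DB] E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.

[DG] Dong, Guo, Cauchy problem for the Navier–Stokes equations with temperature-dependent transport coefficients and large data (2025).

[HS] B. Huang, X. Shi, Nonlinearly exponential stability of compressible Navier–Stokes system with degenerate heat-conductivity, arXiv:1809.00467.

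[JK] H. K. Jenssen, T. K. Karper, One-dimensional compressible flow with temperature dependent transport coefficients, *SIAM J. Math. Anal.* 42 (2010).

[Ko] S. Kouachi, Existence of global solutions to reaction-diffusion systems via a Lyapunov functional, *Electron. J. Differential Equations* (2001).

[KS] A. V. Kazhikhov, V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, *J. Appl. Math. Mech.* 41 (1977), 273–282.

[Li] J. Li, Global well-posedness of the one-dimensional compressible Navier–Stokes equations with constant heat conductivity and nonnegative density, *SIAM J. Math. Anal.* 51 (2019).

[LLS] Y. Li, P. Lu, Z. Shang, Global strong solutions to the 1D full compressible Navier–Stokes equations with temperature-dependent coefficients and vacuum, arXiv:2610.04894.

[LSU] O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva, *Linear and Quasi-linear Equations of Parabolic Type*, American Mathematical Society, 1968.

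[LYZZ] H. Liu, T. Yang, H. Zhao, Q. Zou, One-dimensional compressible Navier–Stokes equations with temperature dependent transport coefficients and large data, *SIAM J. Math. Anal.* 46 (2014); arXiv:1305.5755.

[Na] J. Nash, Continuity of solutions of parabolic and elliptic equations, *Amer. J. Math.* 80 (1958), 931–954.

[PZ] R. Pan, W. Zhang, Compressible Navier–Stokes equations with temperature dependent heat conductivity, *Commun. Math. Sci.* 13 (2015).

[SZZ] Y. Sun, J. Zhang, X. Zhao, Nonlinearly exponential stability for the compressible Navier–Stokes equations with temperature-dependent transport coefficients, *J. Differential Equations* 286 (2021).

[WaZ] H. Wang, R. Zhang, Initial and initial boundary value problems for the Navier–Stokes equations with temperature-dependent transport coefficients and large data, arXiv:2609.24435.

[WZ] T. Wang, H. Zhao, One-dimensional compressible heat-conducting gas with temperature-dependent viscosity, *Math. Models Methods Appl. Sci.* 26 (2016); arXiv:1505.05252.
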